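\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\sm}{\setminus}
\newcommand{\inv}{^{-1}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\LL}{{\mathcal L}}
\renewcommand{\phi}{\varphi}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\partial}

\newenvironment{rem}{\par\medskip\noindent{\it Remark:\/} }{\par\medskip}
\newenvironment{claim}[1]{\par\medskip\noindent\itshape Claim #1:\ \ }{\par\medskip}
\newcommand{\pfclaim}{\noindent{\it Proof of the claim:\/} }

\title{Negatively curved sextic surfaces in $\PP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d\ge 6$ we construct smooth surfaces of degree $d$ in $\PP^3$
that carry a Hermitian metric of negative holomorphic sectional
curvature, a property strictly stronger than Kobayashi hyperbolicity.
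They are general small deformations of scrolls of genus $2$. We also
obtain such a metric on the desingularization of a general small
deformation of the union of two general cones of degree $\ge 4$, provided
that the deformation preserves the multiplicities at the vertices.
\end{abstract}

\maketitle

By the work of Clemens \cite{Cl} and Xu \cite{Xu}, there are no rational
or elliptic curves on a very general surface of degree $d\ge5$ in
$\PP^3$. Recent preprints prove that a general surface is in fact
Kobayashi hyperbolic; see Xie and Zhao \cite{XZ} for $d\ge 18$, and Guo,
Hou and Xie \cite{GHX} for all $d\ge 5$. The earlier examples of low
degree were mostly found by deforming singular surfaces \cite{SZ1}.
Shiffman and Zaidenberg \cite{SZ2} obtained hyperbolic surfaces of every
degree $d\ge8$ from unions of two cones. Duval \cite{Du} obtained a sextic
from six planes, and Ciliberto and Zaidenberg \cite{CZ} used scrolls to
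obtain examples of degrees $6$ and $7$.

Let us call a complex manifold {\it negatively curved} if it has a smooth
Hermitian metric whose Chern connection has negative holomorphic
sectional curvature. A compact negatively curved manifold is hyperbolic,
by the Ahlfors--Schwarz lemma. Demailly \cite[\S8]{De} showed that the
converse fails for projective surfaces; see also \cite{BG}. Thus the
results above do not provide such metrics. Negatively curved surfaces
were constructed by Cheung \cite{Ch}, as fibrations over curves of genus
$\ge2$, and by Mohsen \cite{Mo}, as complete intersections of large degree
in $\PP^n$ with $n\ge6$. Neither construction applies to a smooth surface
in $\PP^3$, and we know of no published example there. In this note we
show that the deformation method gives examples in every degree
$d\ge 6$.

Surfaces of degree $\le 4$ are never hyperbolic \cite{MM}. So the only
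degree that we leave undecided is $d=5$; we comment on it at the end. We
do not claim that our metrics are K\"ahler.

\medskip
A {\it scroll of genus $2$} in $\PP^3$ is the image of a $\PP^1$-bundle
over a curve of genus $2$ under a finite birational morphism that embeds
the fibers as lines. By a {\it general small deformation} of a surface
$\{f=0\}$ in a linear system we mean a surface $\{f+tg=0\}$, where
$\{g=0\}$ is a general member of the system and $0<|t|<t_0(g)$.

\medskip\noindent{\bf Theorem.} {\it {\rm(a)} For every $d\ge6$ there is
a scroll of genus $2$ and degree $d$ in $\PP^3$ whose general small
deformation is smooth and negatively curved. Hence the negatively curved
smooth surfaces of degree $d$ form a nonempty open set in the Hausdorff
topology.

{\rm(b)} Let $X$ be the union of two general cones in $\PP^3$ of degrees
$m,n\ge4$. Consider a general small deformation of $X$ among the surfaces
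of degree $m+n$ with multiplicities at least $m$ and $n$ at the respective
vertices. Its proper transform under the blow-up of the two vertices is
smooth and negatively curved.}

\begin{proof}
We treat both parts together. Let $W$ be a smooth projective threefold,
let $f,g$ be sections of a line bundle on $W$, and put
$$X=\{f=0\},\qquad X_\infty=\{g=0\},\qquad X_t=\{f+tg=0\}.$$
We say that $X$ has {\it ordinary singularities} if its local equation at
each singular point is $xy=0$, $xyz=0$ (a triple point) or $x^2=zy^2$ (a
pinch point). Let $\Ga$ be its singular curve. We make the following
assumptions.
\begin{enumerate}
\item[i)] $X$ has ordinary singularities. Its normalization
$\nu:Y\to X$ is a $\PP^1$-bundle $\pi:Y\to B$ over a smooth, possibly
disconnected curve, and $\nu$ embeds each fiber. We call the images of the
fibers {\it rulings}.
\item[ii)] All components of $B$ and of $\Ga$ have geometric genus $\ge2$.
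\item[iii)] $X_\infty$ meets $\Ga$ transversally and avoids the triple
points and pinch points.
\item[iv)] Every ruling contains at least $3$ points of $\Ga\sm X_\infty$
that are not pinch points.
\end{enumerate}
Conditions of this kind are used in \cite{SZ2,CZ} to exclude limits of
entire curves. We shall show that {\it under {\rm(i)--(iv)}, $X_t$ is
smooth and negatively curved for all small $t\ne0$.} Afterwards we verify
(i)--(iv) in the two cases of the theorem.

Put $D=\nu\inv(\Ga)$ and $X^*=X\sm\Ga=Y\sm D$. Our metric is a sum of
three terms. The first has Poincar\'e growth along $D$, as in \cite{CG},
and has negative curvature in the direction of the rulings. The other two
come from $B$ and from $\Ga$. The main difficulty is to pass from the
second term to the third near the pinch points and the points of
$\Ga\cap X_\infty$.

\medskip
We begin with some curvature rules. We regard Hermitian forms as
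functions on the tangent bundle, and we multiply and compare them as such.
We write $L(\psi)$ for the Levi form of a function $\psi$. The letters
$c,C$ denote positive constants that may change from line to line, and
$P\lesssim Q$ means $P\le CQ$. These constants never depend on $t$ or on
the parameters $\delta,\ep$ below.

For a smooth function $\lambda\ge0$ near $0\in\C$, put
$$N(\lambda)=\inf_{a\in\C}\
\big(|1+a\zeta|^2\lambda\big)_{\zeta\bar\zeta}(0).$$
Then $N(\lambda)=\lambda(0)(\log\lambda)_{\zeta\bar\zeta}(0)$ if
$\lambda(0)>0$, and $N(\lambda)=\lambda_{\zeta\bar\zeta}(0)\ge0$ if
$\lambda(0)=0$. Being an infimum of linear functionals, $N$ is
superadditive. For a smooth semipositive Hermitian form $h$, put
$$R_h(v)=\inf\{N(h(\phi')):\ \phi\text{ a germ of holomorphic curve with }
\phi'(0)=v\}.$$
Suppose that $h$ is a metric, with holomorphic sectional curvature $H$,
and that $v\neq0$. Then
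\begin{equation}\label{gauss}
N(h(\phi'))=-H(v)h(v)^2+h\big((\nabla_v\phi')^\perp\big),
\end{equation}
where $\perp$ denotes the component orthogonal to $v$. Thus $R_h=-Hh^2$,
and our aim is a metric with $R_h>0$ on nonzero vectors. The definition
gives the familiar rules (cf.\ \cite{GR,Wu})
\begin{equation}\label{rules}
R_{h+h'}\ge R_h+R_{h'},\qquad R_{e^\psi h}=e^\psi(R_h+hL(\psi)),\qquad
R_{F^*h}\ge F^*R_h,
\end{equation}
where $F$ is a holomorphic map. For a holomorphic $1$-form $\alpha$ and a
smooth real function $\chi$, it also gives
\begin{equation}\label{form}
R_{\chi^2|\alpha|^2}\ge 2\big(\chi L(\chi)-|\dd\chi|^2\big)|\alpha|^2.
\end{equation}

The first claim is a version of Cheung's argument \cite{Ch}.

\begin{claim}{1}
Let $h$ be a metric and let $\beta=\sum\chi_j^2|dF_j|^2$ be a finite sum,
where $F_j$ is a holomorphic submersion, with one-dimensional fibers, from
an open set $U_j$ to a Hermitian manifold, and $\chi_j\in C_c^\infty(U_j)$.
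Let $V$ be a compact set of nonzero vectors on which $\beta=0$. Suppose
that for each $v\in V$, based at a point $p$, either $R_h(v)>0$, or there
is a $j$ such that $\chi_j(p)\ne0$ and the fiber of $F_j$ has negative
curvature at $p$ for the metric induced by $h$. Then $R_{h+M\beta}>0$ on
$V$ for all large $M$.
\end{claim}

\pfclaim If $\phi'(0)=v\in V$, then
$$N((h+M\beta)(\phi'))=N(h(\phi'))+M\,\beta(\phi')_{\zeta\bar\zeta}(0).$$
So $R_{h+M\beta}(v)$ is nondecreasing in $M$. It is also continuous in
$v$, so it suffices to treat a single vector $v$ of the second kind. The
last term is then at least $M\chi_j(p)^2|w|^2$, where
$w=(F_j\circ\phi)''(0)$. By \eqref{gauss}, $N(h(\phi'))$ is a continuous
function of $w$ that is bounded below. It is positive at $w=0$, since
$\phi$ then has the $2$-jet of a curve in the fiber. Hence the sum has a
positive lower bound for large $M$.

\begin{claim}{2}
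Some neighborhood of $\Ga$ in $W$ is negatively curved.
\end{claim}

\pfclaim Take a metric of negative curvature on the normalization of
$\Ga$. Choose a metric $h$ on $W$ that induces it, and that near each
triple point is the product of the metrics of the three branches. By
\eqref{rules}, $R_h>0$ in a neighborhood of the triple points. Cover the
rest of $\Ga$ by finitely many sets $\{\chi_j\ne0\}$, where $\chi_j$ is
supported in a chart in which $\Ga=\{x_j=y_j=0\}$. Apply Claim 1 with
$F_j=(x_j,y_j)$, taking for $V$ all unit vectors at points of $\Ga$ on
which $\beta=0$. We get $h'=h+M\beta$ with $R_{h'}>0$ on $V$. The function
$\psi=\sum\chi_j^2|F_j|^2$ satisfies $\psi=0$ and $L(\psi)=\beta$ at the
points of $\Ga$. At these points $R_{e^{A\psi}h'}=R_{h'}+Ah'\beta$, which
is positive for large $A$. This proves the claim.

\medskip
Let $S$ be a finite subset of a compact complex manifold with a metric
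$\om$. We denote by $\sigma_S\ge0$ a smooth function that vanishes exactly
on $S$ and equals the squared norm of local coordinates near each point of
$S$. For $\sigma=\sigma_S+\ep$ with $0\le\ep\le1$ we have, wherever
$\sigma>0$,
\begin{equation}\label{sigma}
L(\log\sigma)\ge-C\om,\qquad
L(\log\sigma)+|\dd\log\sigma|^2=\frac{L(\sigma)}\sigma\ge
\frac{c\,\om}\sigma-C\om.
\end{equation}

\begin{claim}{3}
Let $\gamma$ be a metric with $R_\gamma>0$, defined near a compact set,
and fix a sufficiently small $\kappa>0$. On that set, the metrics
$\gamma_\ep=\sigma^{2\kappa}\exp(\sigma^\kappa)\gamma$, $0<\ep\le1$,
satisfy
$$\om^2\lesssim R_{\gamma_\ep},\qquad
\gamma_\ep^2\lesssim\sigma^{1+\kappa}R_{\gamma_\ep}.$$
\end{claim}

\pfclaim By \eqref{sigma},
$L(2\kappa\log\sigma+\sigma^\kappa)\ge
c\kappa^2\sigma^{\kappa-1}\om-C\kappa\om$, with $c,C$ independent of
$\kappa\le1/3$. For small $\kappa$, the last term is absorbed by
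$R_\gamma$ in \eqref{rules}. Thus
$R_{\gamma_\ep}\gtrsim\sigma^{3\kappa-1}\om^2$, which gives both
inequalities.

\medskip
We now construct the first term of the metric. From now on, $\om$ is a
fixed metric on $W$. Let $\gamma_B$ be a metric of negative curvature on
$B$, and put $\eta=\pi^*\gamma_B$. Vectors tangent to the fibers of $\pi$
are called {\it vertical}. Let $T\subset\Ga$ consist of the triple points,
the pinch points, the points of $\Ga\cap X_\infty$, and the images of the
points where $D$ is not transversal to the fibers. This set is finite,
since $D$ contains no fiber by (ii).

By (i) and (iii), each point of $\Ga$ is the origin of a chart of $W$ in
which the pencil has one of the forms below. Indeed, off $X_\infty$ we
absorb the unit factor of $-f/g$ into the coordinates, and at a point of
$\Ga\cap X_\infty$ we take $z=g$. To each chart we attach a function $q_j$
and one or three $1$-forms $\alpha$:
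$$\begin{array}{l|l|l}
X_t& q_j&\alpha\\ \hline
xy=t&|x|^2+|y|^2&dx/x\\
xy=tz&|x|^2+|y|^2&z\,dx/x\\
xyz=t&|xy|^2+|yz|^2+|zx|^2&dx/x,\ dy/y,\ dz/z\\
x^2-zy^2=t&|x|^2+|zy|^2+|y^2|^2&dx/y
\end{array}$$
In particular, $X_t$ is smooth for small $t\ne0$. On $X_t$ we have,
respectively,
$$\frac{dx}x=-\frac{dy}y,\qquad
\frac{z\,dx}x=dz-\frac{z\,dy}y=\frac{y\,dx}t,$$
$$\frac{dx}x+\frac{dy}y+\frac{dz}z=0,\qquad
\frac{dx}y=\frac{y\,dz+2z\,dy}{2x}.$$
So the forms $\alpha$ are holomorphic on $X_t$ for $t\ne0$. The same
identities extend them holomorphically to $t=0$ away from $\Ga$.

Cover $\Ga$ by finitely many such charts $U_j$, so that each point of $T$
lies in only one chart and is its origin. Use these coordinates to define
$\sigma_T$. Add the open set $U_0=W\sm\Ga$, with $q_0=1$ and no forms.
Choose $\chi_j\in C_c^\infty(U_j)$ with $\sum\chi_j^2=1$, and put
$$q=\sum_j\chi_j^2q_j+|t|^2,\qquad
\mu=\om+\sum_j\chi_j^2\sum_{\alpha\text{ in }U_j}|\alpha|^2,$$
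$$s=A_0-\log q,\qquad s_1=A_0-\log(\sigma_T+|t|^2),\qquad
k=k_t=\frac{\mu}{s^2s_1^2}.$$
The constant $A_0$ is chosen so that $s,s_1\ge1$. Then $k$ is a smooth
metric on $X_t$ for small $t\ne0$, and on $X^*$ for $t=0$.

Near a point of $\Ga\sm T$, take coordinates of the first type, and let
$U_j$ be any chart containing that point. The holomorphic functions
occurring in $q_j$ generate the ideal $(x,y)$. Modulo holomorphic forms on
$W$, each $\alpha$ of $U_j$ is zero or a unit multiple of $dx/x$, and at
least one is of the latter kind. (For the fourth type, use
$dx/y=\sqrt z\,d\log(x+y\sqrt z)$.) So near this point of $\Ga$, on $X_t$,
\begin{equation}\label{comp}
q\asymp|x|^2+|y|^2,\qquad \mu\asymp\om+|dx/x|^2.
\end{equation}
Only one chart contributes near a point of $T$. It follows by compactness
that $q_j\lesssim q$ and $|\alpha|^2\lesssim\mu$ on the support of
$\chi_j$. The superadditivity of $N$, applied to $q\circ\phi$, now gives
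$L(\log q)\ge-C\om$. Likewise, \eqref{rules} and \eqref{form} give
$R_\mu\ge-C\mu\om$.

Fix $C_0$ so that $\La:=L(\log q)+C_0\om\ge\om$, and put
$$\Theta_1=\frac{|\dd s|^2}{s^2}+\frac\La s,\qquad
\Theta=\Theta_1+\frac{\om}{(\sigma_T+|t|^2)s_1^2}\gtrsim\om.$$
We have $L(-\log s)=L(\log q)/s+|\dd s|^2/s^2$. The same formula for
$s_1$, together with \eqref{sigma}, shows that
$L(-\log s-\log s_1)\ge c\Theta-C\om$. Therefore
\begin{equation}\label{basic}
R_k\ge k\,(c\Theta-C\om).
\end{equation}

\begin{claim}{4}
On $X^*$, and on $X_t$ for small $t\neq0$, we have
\begin{equation}\label{neck}
R_k\ge ck\Theta-C\om^2.
\end{equation}
On $X^*$ near $D$ we also have $R_k\ge ck\Theta-C\eta^2$. On vertical
vectors, $\Theta/\om$ tends to $+\infty$ as the base point tends to $D$.
\end{claim}

\pfclaim Fix $A>0$, and consider the nonzero tangent vectors $v$ with
$\Theta(v)\le A\om(v)$. For small $t$, the last term of $\Theta$ keeps
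them outside a fixed neighborhood of $T$. Near a point of $\Ga\sm T$ we
have $L(q)\ge c(|dx|^2+|dy|^2)-Cq\om$, while
$L(q)/q=L(\log q)+|\dd s|^2\le s^2\Theta$. Hence
\begin{equation}\label{slow}
|dx(v)|^2+|dy(v)|^2\lesssim qs^2\om(v).
\end{equation}
On $xy=t$ we have $|dx/x|^2=(|dx|^2+|dy|^2)/(|x|^2+|y|^2)$. So
\eqref{comp} and \eqref{slow} give $k(v)\lesssim\om(v)$. This bound is
clear away from $\Ga$.

Now let $t=0$. Then $qs^2\to0$ along $D$. By \eqref{slow}, if unit vectors
$v$ as above approach $D$, their limits are tangent to $D$ at points
outside $\nu\inv(T)$. Such limits are not vertical. Hence
$\om(v)\lesssim\eta(v)$ near $D$. Since $A$ is arbitrary, this proves the
last assertion.

Finally, take $A=2C/c$, with $c,C$ as in \eqref{basic}. For the vectors
just considered, the error term $Ck\om$ in \eqref{basic} is
$\lesssim\om^2$, and it is $\lesssim\eta^2$ on $X^*$ near $D$. For all
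other vectors, \eqref{basic} gives $R_k\ge\frac c2k\Theta$. This proves
the claim.

\medskip
We next work on $X^*$, so that $t=0$. Fix a smooth function
$\tau:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on
$[2,\infty)$. For $0<\delta\le1$, each of the cut-off functions
$$\xi_0=\tau(\delta\log s),\qquad\xi_1=\tau(\delta\log s-1),\qquad
\xi_2=1-\xi_0$$
satisfies
\begin{equation}\label{cut}
|\dd\xi_i|^2\lesssim\delta^2\Theta_1,\qquad
|L(\xi_i)|\lesssim\delta\Theta_1.
\end{equation}
The supports of $\xi_0$ and $\xi_1$ are compact in $X^*$, and the support
of $\xi_2$ shrinks to $D$ as $\delta\to0$.

\begin{claim}{5}
There is a metric $k'$ on $X^*$, equal to $k$ near $D$, such that
$R_{k'}\ge ck\Theta-C\eta^2$ on all of $X^*$.
\end{claim}

\pfclaim On a fiber $F$ of $\pi$, write $k=\lambda|d\zeta|^2$ and put
$\Phi=L(\log\lambda)$. This defines a Hermitian form on vertical vectors,
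with $k\Phi\ge R_k$. By Claim 4, $\Phi\gtrsim\Theta$ near $D$, and
$\Phi/\om$ extends to a continuous function $Y\to(-\infty,+\infty]$.

Let $p\in F\cap D$ be given by $\zeta=0$. Put $a_p=0$ if $\nu(p)$ is a
pinch point or lies on $X_\infty$, and $a_p=1$ otherwise. In the latter
case $\mu|F$ has a logarithmic pole at $p$. In both cases $\mu\ge\om$, and
$s,s_1=O(|\log|\zeta||)$. Thus
$\lambda\gtrsim|\zeta|^{-2a_p}|\log|\zeta||^{-4}$. The mean value of
$\log\lambda$ on the circle $|\zeta|=e^\rho$ is convex in $\rho$ for
$\rho\ll0$. Its slope therefore tends to a limit $m_p\le-2a_p$ as
$\rho\to-\infty$. By Stokes' formula and (iv),
$$\frac1{2\pi}\int_{F\sm D}i\dd\bar\dd\log\lambda
=-2-\frac12\sum_pm_p\ \ge\ -2+\sum_pa_p\ \ge\ 1,$$
where the value $+\infty$ is allowed. So there is a smooth form
$\Phi_0<\Phi$ on $F$ with integral zero. Solving $L(\psi)=-\Phi_0$, we get
$\Phi+L(\psi)>0$ on $F$. For a smooth extension of $\psi$, this inequality
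persists on nearby fibers. A partition of unity on $B$ then yields
$\psi\in C^\infty(Y)$ for which it holds on every fiber. On vertical
vectors $L(\psi)=O(\om)=o(\Theta)$ near $D$, so that in fact
$\Phi+L(\psi)\gtrsim\Theta$ everywhere.

By \eqref{cut}, on vertical vectors we have
$$\Phi+L(\xi_0\psi)\ge\xi_0(\Phi+L(\psi))+(1-\xi_0)\Phi-C\delta\Theta>0$$
if $\delta$ is small. Fix such a value, for the purpose of this claim
only. The metric $e^{\xi_0\psi}k$ equals $k$ near $D$ and induces negative
curvature on all the fibers. Near $D$ we already have $R_k>0$ on vertical
vectors. Take $\chi\in C_c^\infty(X^*)$ equal to $1$ on a sufficiently
large compact set, and apply Claim 1 to $\pi$ and the vertical unit
vectors over the support of $\chi$. We obtain a metric
$k'=e^{\xi_0\psi}k+M\chi^2\eta$ with $R_{k'}>0$ on all vertical vectors,
that is, wherever $\eta=0$. The required inequality holds near $D$ by
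Claim 4, and elsewhere by compactness.

\medskip
Let $r$ be the minimum of $1$ and the distance to $\nu\inv(T)$, for a
fixed metric on $Y$. The next estimate controls the error caused by
cutting off the two remaining terms.

\begin{claim}{6}
For each fixed $\kappa>0$ we have $r^{2+2\kappa}\Theta_1^2\lesssim k\Theta$
on $X^*$.
\end{claim}

\pfclaim It suffices to show that
\begin{equation}\label{two}
r^2(|\dd s|^2+\La)\lesssim\mu,\qquad \La\lesssim s_1^2\Theta.
\end{equation}
Indeed, these inequalities give
$$\Theta_1^2\lesssim\frac{|\dd s|^4}{s^4}+\frac{\La^2}{s^2}
\lesssim\frac{\mu}{r^2s^2}\,s_1^2\Theta=\frac{s_1^4}{r^2}\,k\Theta,$$
and $r^{2\kappa}s_1^4$ is bounded because $\sigma_T\circ\nu\gtrsim r^4$.

We check \eqref{two} locally on $Y$. Away from the pinch points, $\nu$ is
an immersion, and $q$ is a smooth positive multiple of $|e|^2$, where $e$
is a reduced local equation of $D$. Hence $\La\lesssim\om$ and
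$|\dd s|^2\lesssim|de/e|^2+\om$. The table shows that
$|de/e|^2\lesssim\mu$, except over $\Ga\cap X_\infty$. There, on the sheet
$x=0$ say, we have $e=y$ and
$\mu\gtrsim|dy|^2+|z\,dy/y|^2\asymp r^2|de/e|^2$. So \eqref{two} holds in
these cases.

At a pinch point, $\nu$ is given by $(u,y)\mapsto(x,y,z)=(uy,y,u^2)$, and
$$q=|y|^2(|u|^2+|u|^4+|y|^2)\asymp|y|^2r^2.$$
Since $d(zy)/y=u\,dx/y+dz/2$, we get
$$r^2\big(|\dd s|^2+L(\log q)\big)=\frac{r^2L(q)}q\lesssim
\Big|\frac{dx}y\Big|^2+\Big|\frac{d(zy)}y\Big|^2+|dy|^2\lesssim\mu.$$
This gives the first inequality. For the second, suppose first that
$|y|\ge|u|^2$. Then $q\ge|y|^4\gtrsim\sigma_T^2$, so $s\lesssim s_1$ and
$\La\le s\Theta\lesssim s_1\Theta$. If instead $|y|\le|u|^2$, we write
$\log q=\log|uy|^2+\log(1+|u|^2+|y/u|^2)$. As
$\om\gtrsim|dy|^2+|u\,du|^2$, we obtain
$$\La\lesssim|du|^2+|d(y/u)|^2+\om\lesssim\frac\om{|u|^2}\lesssim
\frac\om{\sigma_T}\le s_1^2\Theta.$$
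This proves the claim.

\medskip
We can now assemble the metric. Apply Claim 3 to $\gamma_B$, with
$S=\pi(\nu\inv(T))$, and let $h_1$ be the pullback to $Y$ of the resulting
metric. Apply it also, with $S=T$ and the same $\kappa$ and $\ep$, to the
metric of Claim 2. This gives a metric $h_2$ on a compact neighborhood $U$
of $\Ga$ in $W$. By \eqref{rules}, on $X^*$ and $X^*\cap U$ respectively,
\begin{equation}\label{hi}
R_{h_1}\gtrsim\eta^2,\qquad R_{h_2}\gtrsim\om^2,\qquad
h_i^2\lesssim(r^2+\ep)^{1+\kappa}R_{h_i}.
\end{equation}
Let $\delta$ be so small that the support of $\xi_2$ lies inside $U$ and
inside the region where $k'=k$. Choose $\ep>0$ with $\ep\le r^2$ on the
compact set $\{\delta\log s\le3\}\subset X^*$. On this set, \eqref{cut},
\eqref{hi} and Claim 6 give, for $i=1,2$,
\begin{align*}
R_{\xi_i^4h_i}&\ge\xi_i^4R_{h_i}-C\delta\,\xi_i^2h_i\Theta_1\\
&\ge\xi_i^4R_{h_i}-C\delta\,(\xi_i^4R_{h_i})^{1/2}(k\Theta)^{1/2}
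\ \ge\ \tfrac12\xi_i^4R_{h_i}-C\delta^2k\Theta.
\end{align*}
The resulting inequality also holds off this set, where $\xi_i$ is
locally constant. Put
$$h=k'+M(\xi_1^4h_1+\xi_2^4h_2).$$
At every point, $\xi_1=1$ or $\xi_2=1$. In the first case
$\frac M2R_{h_1}$ absorbs the term $C\eta^2$ of Claim 5. In the second,
$\frac M2R_{h_2}$ absorbs the term $C\om^2$ of \eqref{neck}. This requires
only that $M$ exceed a constant independent of $\delta$ and $\ep$. We fix
such an $M$ and obtain
$$R_h\ge(c-CM\delta^2)\,k\Theta.$$
We then fix $\delta$ so small that the right side is positive, and finally
we fix $\ep$ as above.

Near $\Ga$ we have $h-k_0=Mh_2$. Hence $h-k_0$ is the restriction to $X^*$
of a smooth Hermitian form $\theta$ on $W$ that equals $Mh_2$ near $\Ga$.
Consider $k_t+\theta$ on $X_t$. In a fixed neighborhood of $\Ga$, it is a
metric with $R>0$ for all small $t\ne0$, by \eqref{neck}, \eqref{rules} and
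the choice of $M$. Outside a smaller neighborhood, $(X_t,k_t+\theta)$
converges smoothly to $(X,h)$ as $t\to0$. So there too it is a metric with
$R>0$ for small $t$. Thus (i)--(iv) imply that $X_t$ is negatively curved.

\medskip
It remains to verify the assumptions. Suppose that (i) and (ii) hold, and
that
\begin{enumerate}
\item[v)] every ruling contains at least $3$ points of $\Ga$ other than
pinch points, and all but finitely many rulings contain at least $4$.
\end{enumerate}
Suppose also that our linear system has no base points on $\Ga$ and
separates the points of $\Ga$. Then a general $X_\infty$ satisfies (iii),
by Bertini's theorem, and it avoids the points of $\Ga$ on the finitely
many exceptional rulings. The pairs of distinct points of $\Ga$ on a
common ruling form a one-dimensional family, and each pair imposes two
conditions. So a general $X_\infty$ contains no such pair, and (iv) holds.

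For part (b), write the cones as $f_1(z_1,z_2,z_3)=0$ and
$f_2(z_1,z_2,z_4)=0$, and let $W$ be the blow-up of their vertices. The
proper transforms of the cones are $\PP^1$-bundles over smooth plane
curves of genus $\ge3$. By Bertini's theorem they meet transversally. Since
neither cone contains the vertex of the other, $\Ga$ contains no ruling,
and each of its components dominates these plane curves. This gives (i)
and (ii). As observed in \cite{SZ2}, the points of $\Ga$ on a ruling of
the first cone correspond to the points of a fiber of the projection
$(z_1:z_2)$ of the plane curve $\{f_2=0\}$. For general $f_2$ this
projection has simple branching, so every fiber has at least $n-1$ points,
and a general fiber has $n$. The same argument applies to the second cone,
and (v) follows. Finally, the system contains all products
$g_1(z_1,z_2,z_3)g_2(z_1,z_2,z_4)$ of forms of degrees $m$ and $n$. These
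have no base points on $\Ga$ and separate its points, since $\Ga$ misses
the line $z_1=z_2=0$. This proves (b).

Part (a) follows from the next claim, with $W=\PP^3$; the openness
assertion holds because $R_h$ depends continuously on the $2$-jet of a
metric $h$. Closely related facts on scrolls are proved in \cite{CZ}. We
include a proof of the exact statement that we need.

\begin{claim}{7}
For every $d\ge6$ there is a scroll of genus $2$ and degree $d$ in $\PP^3$
that satisfies {\rm(i), (ii)} and {\rm(v)}.
\end{claim}

\pfclaim Let $B$ be a curve of genus $2$ with simple Jacobian. We write
$\ell_b$ for the ruling over $b\in B$. We first construct, for each $d$,
an irreducible family whose general member satisfies (i).

Suppose that $d\ge8$. Let $\E$ be a stable bundle of rank $2$ and degree
$d$ on $B$, and put $\LL=\det\E$. By stability and Serre duality,
$H^1(\E(-Z))=0$ for all effective divisors $Z$ of degree $\le2$. So
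$H^0(\E)$ embeds $Y=\PP(\E)$ in $\PP^{d-3}$. A general projection of a
smooth projective surface to $\PP^3$ is finite and birational onto a
surface with ordinary singularities (\cite[Ch.~4, \S6]{GH}, \cite{Ma}).
Thus a general $4$-dimensional subspace $V\subset H^0(\E)$ gives a scroll
satisfying (i). For $b\ne b'$ the map $H^0(\E)\to\E_b\oplus\E_{b'}$ is
onto. Hence $\ell_b=\ell_{b'}$ is a condition of codimension $4$ on $V$,
and for general $V$ all the rulings are distinct. For the same reason, any
two given rulings are disjoint for general $V$.

Suppose that $d=6$ or $7$. Embed $B$ in $\PP^{d-2}$ by a line bundle $\LL$
of degree $d$. Every effective divisor of degree $d-3$ then spans a
$\PP^{d-4}$, by Riemann--Roch. Let $I$ be the space of quadrics containing
$B$. A curve of genus $2$ embedded by a complete system of degree $\ge6$
is cut out scheme-theoretically by quadrics \cite{SD}. So a general
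$Q\in I$ is smooth: off $B$ by Bertini's theorem, and along $B$ because
$I$ generates the twisted conormal bundle, which has rank $>1$. We identify
$Q$ with the Grassmannian of lines in $\PP^3$ if $d=7$, and with a
hyperplane section of it if $d=6$. This gives a family of distinct lines
$\ell_b$ and a map $\nu:Y\to\PP^3$. Using local liftings $P$ of $B$ to
$\C^{d-1}$ and the polar form of $Q$, put
$$\Delta(b,b')=Q(P(b),P(b')),\qquad \Delta_0(b)=Q(P'(b),P'(b)).$$
The lines $\ell_b,\ell_{b'}$ meet exactly when $\Delta(b,b')=0$. Concurrent
lines lie in a plane of the Grassmannian, so no four of our lines are
concurrent if $d=7$. No three are concurrent if $d=6$, because $Q$ then
contains no plane. For general $Q$ we also have the following properties.
\begin{enumerate}
\item[1)] $\Delta_0$ has simple zeros, and $d\Delta\ne0$ at the zeros of
$\Delta$ off the diagonal.
\item[2)] On triples of distinct points, the three equations
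$\Delta(b_i,b_j)=0$ are transversal.
\item[3)] There are no $b\ne b'$ with
$\Delta_0(b)=\dd_1\Delta(b,b')=\Delta(b,b')=0$.
\end{enumerate}
Indeed, no secant or tangent line of $B$ lies on all the quadrics of $I$,
so (1) follows from Bertini's theorem. If $d=6$, a solution of the
equations in (2) or (3) would give a plane in $Q$. If $d=7$, it suffices
by generic smoothness to show that in each case the three equations are
independent linear conditions on $Q$. The members of $I$ singular at $b$
are the quadrics through the curve embedded by $\LL(-b)$, and they cut out
that curve. For (2), we can therefore find a quadric singular at $b_1$
with $\Delta(b_2,b_3)\ne0$, and similarly after permuting the points. For
(3), we can find one singular at $b'$ with $\Delta_0(b)\ne0$, one singular
at $b$ with $\dd_1\Delta(b,b')\ne0$, and one with $\Delta(b,b')\ne0$.

To deduce (i), choose affine coordinates centered at a point of $\nu(Y)$,
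so that each sheet through this point has the form
$\nu(u,y)=(y,\,p(u)+yw(u))$, with $p,w\in\C^2$ and $p(0)=0$. Up to units,
$\Delta_0=\det(p',w')$, and for two sheets
$\Delta=\det(p-\tilde p,\,w-\tilde w)$. If $\nu$ is not immersive at the
origin, then $p'(0)=0$, and $\det(p'',w')(0)\ne0$ by (1). So
$\nu_y,\nu_{uu},\nu_{uy}$ are independent, which is Whitney's criterion
for a pinch point. By (3), no other sheet passes through this point. If
two immersed sheets had the same tangent plane, then both partial
derivatives of $\Delta$ would vanish, contrary to (1). A vector tangent to
three sheets defines a first order motion of three rulings that preserves
their incidences. By (2) this motion is trivial. So the vector is tangent
to three distinct lines, and is zero. Thus $\nu$ is finite and birational,
and its image is a scroll of degree $d$ satisfying (i). Here too, any two
given rulings are disjoint for general $Q$.

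We now let $d\ge6$ be arbitrary. Sending a point of $\Ga$ to the pair of
rulings through it maps each component of $\Ga$ birationally onto a curve
in $\operatorname{Sym}^2B$. This curve is not the canonical pencil, since
a given pair of conjugate rulings is disjoint. So it maps birationally
onto a curve in the Jacobian of $B$. The Jacobian being simple, that curve
has genus $\ge2$, and (ii) holds. The adjunction formula
$K_Y=\nu^*{\mathcal O}(d-4)-D$ shows that $D$ has degree $d-2\ge4$ on the
fibers. This gives the second half of (v).

A pinch point has only one preimage in $Y$. To finish, it suffices to show
that every ruling $\ell_b$ has $3$ points lying on other rulings. We fix
$b$ and estimate the codimension of the set of parameters for which this
fails. The other rulings that meet $\ell_b$ correspond to the zeros, other
than $b$, of a section $\varsigma$ of $\LL(-2b)$, defined as follows. If
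$d\le7$, then $\varsigma=\Delta(b,\cdot)$; the linear map
$Q\mapsto\varsigma$ is onto $H^0(\LL(-2b))$, since $I$ cuts out $B$. If
$d\ge8$, we parametrize $V$ by its bases $a_1,\dots,a_4$ with
$a_3,a_4\in H^0(\E(-b))$, and $\varsigma=a_3\wedge a_4$. Here $\E(-b)$ is
globally generated. So outside a set of codimension $\ge2$, one of
$a_3,a_4$, say $a_3$, vanishes nowhere as a section of $\E(-b)$. As $a_4$
varies, $\varsigma$ then runs linearly through a base point free space of
dimension $d-5\ge3$.

Let $j$ be the number of distinct zeros of $\varsigma$ other than $b$, with
$j=0$ if $\varsigma=0$. By Bertini's theorem, $j=d-2$ for general
parameters. Next, the divisors in $|\LL|$ supported on at most $3$ points
form a set of dimension $\le1$. Indeed, for positive $n_i$ the map
$(b_1,b_2,b_3)\mapsto\sum n_ib_i\in\operatorname{Pic}B$ has rank $2$
unless all the $b_i$ lie in one fiber of the hyperelliptic map. Hence, for
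all but finitely many $b$, only finitely many members of $|\LL(-2b)|$ have
$j\le2$. For these $b$, the condition $j\le2$ has codimension $\ge2$ in
the parameters.

At most two other rulings pass through any point of $\ell_b$, and at most
one if $d=6$. So a failure with $j\ge3$ requires that $d\ge7$, that
$j\le4<d-2$, and that two rulings $\ell_{b_1},\ell_{b_2}$ meet $\ell_b$ at
the same point. The inequality $j<d-2$ has codimension $\ge1$, and the
coincidence is a further nontrivial condition. Indeed, if $d=7$, adding to
$Q$ a suitable quadric singular at $b$ changes $\Delta(b_1,b_2)$ and
preserves $\varsigma$. If $d\ge8$, the two intersection points are the
values of $(a_1:a_2)$ at two distinct points of $Y$ determined by
$a_3,a_4$, and these values differ for general $a_1,a_2$.

Thus failure has codimension $\ge1$ for every $b$, and codimension $\ge2$
for all but finitely many $b$. A general member of our family therefore
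satisfies (v). This proves the claim and the theorem.
\end{proof}

\begin{rem}
Suppose that in part (b) we take for $X_\infty$ a general surface of degree
$m+n$, as in \cite{SZ2}. The construction of $h$ uses the pencil only near
$\Ga$. So for small $t$ it still gives a metric on $X_t$ with negative
holomorphic sectional curvature outside any prescribed neighborhood of the
two vertices. We do not know whether these surfaces are negatively curved
everywhere. This is why part (a) uses scrolls, which have no vertices.

The sextics in part (a) have $c_1^2/c_2=24/108=2/9$. This lies below the
interval $(2/7,2/3)$ of Chern slopes of the negatively curved surfaces
constructed by Broder and Gaussier \cite{BG}.

The method stops at degree $6$. A ruling of a quintic scroll satisfying
(i) and (ii) meets $\Ga$ in at most $3$ points, so (iv) fails for the
rulings through $\Ga\cap X_\infty$. Some quintics are also excluded by
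Demailly's inequality \cite[\S8]{De}: on a compact negatively curved
surface, an irreducible curve of geometric genus $g$ whose branches have
multiplicities $m_i$ satisfies $2g-2>\sum(m_i-1)$. On a smooth surface
$z_4^5=f(z_1,z_2,z_3)$, the curve over an inflection tangent of $\{f=0\}$
either has a rational component, or has genus $2$ and a branch of
multiplicity $3$. Hence no such quintic is negatively curved. Whether some
other quintic is negatively curved remains open.
\end{rem}

\end{document}
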